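# Feigenbaum universality for every real critical exponent r ≥ 50

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove exponential convergence of renormalization, uniqueness of its periodic points, and hyperbolicity of its attractor for unimodal maps of bounded type with any real critical exponent r ≥ 50. Global results of this kind were known only for even integers and for exponents very close to them. The main step is a packing inequality that rules out bounded infinitesimal deformations preserving the combinatorics.

## 1. Introduction

For r > 1, let 𝒰_r be the set of maps f(x) = φ(|x|^r) of [−1,1] into itself, where φ = φ_f is C³ on [0,1], φ′ < 0 and φ(0) = 1.

The map f is *renormalizable* if, for some p ≥ 2, the interval Δ = [−|λ|,|λ|] with λ = f^p(0) ≠ 0 satisfies f^p(Δ) ⊂ Δ, and Δ, …, f^{p−1}(Δ) have disjoint interiors. For the least such p put

Rf(x) = f^p(λx)/λ.

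The *combinatorics* of an infinitely renormalizable map is the sequence of permutations of these intervals. The map has *type ≤ p̄* if all the periods are at most p̄.

The universality conjecture of Feigenbaum [F] and Coullet–Tresser [CT] says that the asymptotics of Rⁿf depend only on the combinatorics and on r. It explains this by hyperbolicity of R, with one unstable direction.

**Known results.**

- For even integers r, the conjecture follows from work of Lanford [La], Sullivan [S], McMullen [Mc] and Lyubich [Ly]; see also [FMP] and [AL]. The global theory uses polynomial-like extensions, which do not exist for other r.
- For every r > 1, the period-doubling fixed point exists (Epstein [E]), and so do periodic points of all types (Martens [Ma]). These results give neither uniqueness nor convergence.
- For period doubling there are local results near r = 1 [CEL] and computer-assisted results near r = ∞ [EW].
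- The best global result for non-integer r is due to Gorbovickis and Yampolsky [GY], following Cruz and Smania [CS]. It gives the bounded-type conjecture for r sufficiently close to an even integer, by perturbation.

Kozlovski and van Strien [KS] record the convergence problem for general exponents as open, even for period doubling.

**Theorem A.** *Let r ≥ 50 be real and let p̄ ≥ 2.*

1. *There is θ = θ(r,p̄) < 1 such that any f, g ∈ 𝒰_r with the same combinatorics of type ≤ p̄ satisfy*

   ‖φ_{Rⁿf} − φ_{Rⁿg}‖_{C¹[0,1]} ≤ C(f,g) θⁿ.

2. *Each periodic combinatorics is realized by exactly one periodic point of R in 𝒰_r. In particular, the period-doubling fixed point is unique.*

3. *The closure of the periodic orbits of type ≤ p̄ attracts every map of type ≤ p̄. It is uniformly hyperbolic, with exactly one unstable direction, for an iterate of R acting on the Banach space of §2.*

The threshold 50 does not depend on p̄. It comes from the constants in Lemma 4. We do not settle the range 1 < r < 50.

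**Method.** Buczolich and Keszthelyi [BK] constrain the kneading-preserving deformations of a skew tent map by a packing argument: the intervals of monotonicity of an iterate are disjoint and must fit into [0,1]. The constraint is expressed through an invariant density. They prove it for periodic combinatorics and then pass to limits.

Our argument resembles theirs, with area in place of length. The two inverse branches of |x|^r miss a wedge W in the half-plane. The pullbacks of W are disjoint and must fit into the half-plane. This gives a Frobenius–Perron density of controlled mass, and against this density every bounded deformation can be strictly shortened. Hence there are no such deformations, and the known picture at r = 50 continues to all larger r.

Towers are due to Sullivan and McMullen. Area arguments for holomorphic maps go back to Thurston; see also Tsujii [T]. Deducing hyperbolicity from the absence of bounded linear orbits is an idea of Mañé and of Sacker–Sell.

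## 2. Background

Fix p̄ and r₁ > 50, and let r ∈ [50,r₁]. Put ℂ_b = ℂ ∖ {x ∈ ℝ : |x| ≥ b}.

### Facts from renormalization theory

Facts (R1)–(R3) are the real bounds and their standard consequences; see [S], [MS, Chs. II–VI], [Ma] and [FMP]. They hold for all real exponents. The exponent enters their proofs only through distortion estimates for x^{1/r}, so the constants are uniform on [50,r₁].

**(R1)** There are δ, θ₀ ∈ (0,1) with the following property. Let 𝓔 be the compact set of those φ for which −1+δ ≤ φ(1) ≤ 0 and ψ = φ⁻¹ extends univalently to ℂ_{1+δ}. If f has type ≤ p̄, then φ_{Rⁿf} is at C¹ distance O(θ₀ⁿ) from 𝓔.

A *tower* is a two-sided R-orbit of type ≤ p̄ with all its φ's in 𝓔. Let 𝒦 be the set of pairs (r,φ) that occur in towers.

**(R2)** The towers form a compact set in the product topology, and their combinatorics varies continuously. Limits of shifts of a forward orbit of type ≤ p̄ are towers with the limiting combinatorics. Uniformly on 𝒦:

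- δ ≤ |λ| ≤ 1−δ, and the intervals of the N-th renormalization cycle have length O(θ₀^N);
- f extends to a unimodal map of T = [−β,β] with f(±β) = −β and 1+δ ≤ β ≤ 1/δ;
- ψ extends univalently to ℂ_β.

**(R3)** Maps in 𝒦 have negative Schwarzian derivative. The iterated preimages of 0 are dense in T. Orbits that avoid a neighbourhood of 0 expand exponentially. The branches of the first entry map to a central restrictive interval (the interval T of a later renormalization) are onto and have uniformly bounded distortion.

We use the even-exponent theory only for r = 50.

**(R4)** ([S], [Mc], [Ly], [AL]; see [GY].) For r = 50, each two-sided combinatorics of type ≤ p̄ is realized by exactly one tower. These towers are hyperbolic with one unstable direction.

### The analytic operator

Let D = {|x| < 1+δ/2}. By Koebe's theorem there is ε > 0 such that ψ(D) contains the 3ε-neighbourhood of [0,1] for every φ ∈ 𝓔. Let Ω and Ω′ be the ε- and 2ε-neighbourhoods of [0,1]. Let 𝔅 be the real Banach space of bounded holomorphic functions on Ω that are real on ℝ and vanish at 0.

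If q is the period of the N-th renormalization, then R^N is given by

φ ↦ λ⁻¹ f^{q−1}(φ(|λ|^r y)),  λ = f^q(0),

where each |x|^r is read as the appropriate (±x)^r.

Let (r,φ) ∈ 𝒦 and y ∈ Ω′. The intermediate points of this composition lie in pullbacks of λD. By the Schwarz lemma, each pullback lies in the disc whose diameter is its real trace. These traces avoid 0, and by Koebe's theorem they have length O(θ₀^N). So for large N all arguments of φ lie in a fixed compact subset of Ω.

Fix such an N, large enough that also |λ| < δ/2. Then 𝐑 = R^N is analytic in (r,φ) on a neighbourhood of 𝒦 in ℝ × (1+𝔅), with bounded first and second derivatives. Its values are uniformly bounded on Ω′. Hence the operators D𝐑 send the unit ball of 𝔅 into one compact set.

From now on towers are indexed by steps of 𝐑, and λ_n is the scaling factor of such a step.

**Theorem B.** *Let (f_n) be a tower with r ≥ 50. Every bounded sequence (ξ_n)_{n∈ℤ} in 𝔅 with ξ_{n+1} = D𝐑(φ_n)ξ_n is zero.*

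We prove this in §§3–6 and deduce Theorem A in §7.

### Vector fields

All vector fields, Beltrami differentials and area forms will be symmetric under complex conjugation. Area integrals are taken in the upper half-plane ℍ.

An *extension* of v: ℝ → ℝ is a continuous V: ℂ → ℂ with V|ℝ = v, V = o(|z|²) at infinity, and ∂̄V ∈ L^∞. We use two classical facts [GL].

**(Z1)** The function v has an extension if and only if it is Zygmund, that is, continuous with |v(x+t)+v(x−t)−2v(x)| ≤ C|t|. On a fixed disc, |V| ≤ C(‖∂̄V‖_∞+|V(0)|+|V(1)|).

**(Z2)** Every bounded μ equals ∂̄V for some such V. Call μ *trivial* if V|ℝ is affine. This holds if and only if ∫μQ = 0 for every integrable holomorphic Q on ℍ. It suffices to test Q(y) = (y−ω̄)⁻⁴ with ω ∈ ℍ.

## 3. A bounded solution gives Zygmund vector fields

Fix a tower and a bounded solution (ξ_n). A dot denotes the first variation when each φ_n is moved in the direction ξ_n. Put

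ℓ₀ = 1, ℓ_{n+1} = λ_nℓ_n, κ_n = ℓ̇_n/ℓ_n,

Φ_n(y) = ℓ_nφ_n(y/|ℓ_n|^r), F_n(x) = Φ_n(|x|^r), Ψ_n = Φ_n⁻¹.

The map F_n acts on T_n = ℓ_n[−β_n,β_n]. If q_n is the period of the n-th step, then Φ_{n+1} = F_n^{q_n−1}∘Φ_n. This identity persists to first order.

On ℂ∖ℝ define ρ_±(y) = ±y^{1/r}, using the principal root. The inverse branches of F_n are the univalent maps g_± = ρ_±∘Ψ_n of ℂ∖ℝ into itself. An *n-word* is a finite, possibly empty, composition of them.

Choose δ₁ < δ/2 so that X = [−1−δ₁,1+δ₁] satisfies f_n(X) ⊂ [−1,1] and (1+δ₁)^r < 1+ε/2. A point x ∈ X at level n may make one of two *moves*:

- if |x| ≥ |λ_n|/2, it may go to f_n(x) at level n;
- if |x| ≤ |λ_n|, it may go to x/λ_n at level n+1.

The moves are uniformly smooth, and their derivatives are bounded away from zero.

**Lemma 1.** *There are c > 0 and γ > 1 such that any k consecutive moves have derivative at least cγ^k in absolute value.*

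*Proof.* The infinite sequences of moves, over all towers, form a compact shift-invariant set. So it suffices to show that the derivative is unbounded along each of them.

If there are finitely many rescalings, this follows from (R3). If the orbit reaches 0, it only rescales from then on, and the claim is clear.

Otherwise let n be the initial level and let m > n. The orbit of moves passes through the first entry of the F_n-orbit into int T_m, because the iterates skipped at level j lie outside int T_j. Since β|λ| < 1/2, it is then forced to rescale until it is at level m−1.

By (R3), its derivative at that moment is at least c|ℓ_n|/|J_m|, where J_m is the domain of the first entry branch. The entry times tend to infinity and preimages of 0 are dense, so |J_m| → 0. ∎

Let δ₀ = ½ inf|λ_n|. On an interval of length at most δ₀, one of the moves is allowed at every point. Starting from an interval J₀ ⊂ X, apply moves until the first time K with |J_K| > δ₀. Lemma 1 gives

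|J_k| ≤ Cγ^{−(K−k)}.  (1)

In particular, the composition has bounded distortion.

**Lemma 2.** *For every interval J ⊂ ℓ_nX there are d > 0 and an n-word G that extends univalently to ℂ_d, with G((−d,d)) ⊂ J and d|G′(0)| ≍ |J|. The constants are uniform.*

*Proof.* By (R3) and compactness, J_K contains an interval that a bounded iterate maps diffeomorphically, with bounded distortion, onto a definite neighbourhood of 0. Pull this interval back to J using (1), and let G be the inverse branch. ∎

Let I_n = ℓ_n[f_n(1),1]. Let O₂ be its complex δ₂|ℓ_n|-neighbourhood. We choose δ₂ < δ₁/2 so small that Ψ_n(O₂) stays well inside |ℓ_n|^rΩ, and the real points in the closures of g_±(O₂∖ℝ) lie in ℓ_nX.

**Lemma 3.** *There are Zygmund functions v, u on ℝ, vanishing at 0, such that*

u(|x|^r) = (|x|^r)′ v(x) on ℝ,  v∘Φ_n = Φ_n′u + Φ̇_n on Ψ_n(O₂∩ℝ).  (2)

*The normalized fields*

v_n(x) = v(ℓ_nx)/ℓ_n − κ_nx,  u_n(y) = u(|ℓ_n|^r y)/|ℓ_n|^r − rκ_ny

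*are uniformly bounded on [0,1]. If u is linear, then every ξ_n is zero.*

*Proof.* For an iterated preimage x ∈ X of 0 under f_n, let v_n(x) be its velocity under the variation. Then v_n(0) = 0 and

v_n(λ_nx) = λ_nv_{n+1}(x) + λ̇_nx.  (3)

For each move m we have v_new∘m = m′v_old + ṁ. The moves eventually take x to 0, and the ṁ are uniformly bounded. By Lemma 1, the v_n are uniformly bounded.

Take two such points a < b and follow [a,b] as in (1). The divided difference e_k = v[a_k,b_k] is the variation of log|J_k|. It changes by a bounded amount at each move, and e_K is bounded. Hence |e_k| ≤ C(K−k+1). So v_n is log-Lipschitz and extends continuously to X.

Now take three such points a < b < c and follow [a,c]. A move m changes log((c−b)/(b−a)), up to orientation, by

log|m[b,c]| − log|m[a,b]| = (c−a)Θ(a,b,c,m),

where Θ is uniformly smooth. At step k the variation of this term is O(|J_k|(K−k+1)), which is summable by (1).

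If b−a ≍ c−b, both final intervals have definite length. Therefore |v_n[b,c] − v_n[a,b]| ≤ C, and the v_n are uniformly Zygmund.

By (3), the formulas v(x) = ℓ_nv_n(x/ℓ_n)+κ_nx agree on overlaps. The Zygmund seminorm is scale invariant and ignores linear terms. So they define a Zygmund function on ℝ, and v∘F_n = F_n′v+Ḟ_n on ℓ_nX.

Define u by the second equation in (2). By the chain rule this does not depend on n, and the domains exhaust ℝ as n → −∞. The first equation in (2) follows. Since u_n = (v_n∘φ_n−ξ_n)/φ_n′, the u_n are uniformly bounded and uniformly Zygmund.

If u is linear, so is v_n. But v_n(1) = ξ_n(0) = 0, so v_n = 0. Then ḟ_n = 0, that is, ξ_n = 0. ∎

## 4. Extension across the wedge

A *weight* is a positive area form σ on ℍ such that log((Im z)²σ(z)) is 4-Lipschitz for the hyperbolic metric |dz|/Im z. We need three properties.

**(W1)** Convergent sums of weights are weights. The form |y−ω̄|⁻⁴ is a weight for every ω ∈ ℍ.

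**(W2)** The pullback of a weight by an injective conformal or anticonformal map G: ℍ → ℍ is a weight.

To see this, let 𝖽 ≤ 1 be the hyperbolic derivative of G. Pick's inequality |a₂| ≤ 2|a₁|(1−|a₁|), for univalent self-maps of the disc fixing 0, gives |∇log 𝖽²| ≤ 4(1−𝖽) in the hyperbolic metric. The new Lipschitz constant is at most 4𝖽+4(1−𝖽) = 4.

**(W3)** In the coordinate log y = t+is, with 0 < s < π, every positive density with |∇σ| ≤ 2σ is a weight. This holds because the hyperbolic density there is 1/sin s.

The images of ρ_± miss the wedge

W = {π/r < |arg x| < π−π/r}.

In the next lemma, objects in the y-plane are written in the coordinate t+is = log y.

**Lemma 4.** *Let r ≥ 50, let U be an extension of u, and put μ = ∂̄U. There is an extension V of v, with μ̃ = ∂̄V, such that:*

(a) *ρ_±\*V = U.*

(b) *In the coordinate log x, μ̃ is real where |arg x−π/2| ≤ 2π/r.*

(c) *For each weight σ with ∫_Wσ < ∞, there are weights σ₀, σ₁ and a function w(t) > 0 with ∫(σ₀+σ₁) = ∫_Wσ and*

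∫_W |μ̃|²σ ≤ ∫|μ|²(σ₀+σ₁) − (1/10)∫(Im μ)² w.  (4)

*Moreover w ≤ σ₁, |∇σ₁| ≤ σ₁/2, |w′| ≤ w/10, and ∫w ≥ c_r∫_Wσ, where c_r > 0 depends only on r.*

*Proof.* **Construction.** Write U(y)/y = A+iB. Both A and B are 2π-periodic in s; A is even and B is odd. Let A₀(t) be the mean of A over s, and put

a = A−A₀, μ₀ = A₀′/2, ν = μ−μ₀ = ∂̄(a+iB).

By (Z1) and scaling, a+iB is bounded. Since 2Re μ = A_t−B_s, the real function μ₀ is the mean of Re μ over 0 < s < π. Hence

πμ₀² = ∫₀^π (|μ|²−|ν|²) ds.  (5)

In the first quadrant of the x-plane use the coordinate r log x = t+is. Here 0 < s < h, where h = rπ/2. Choose s₀ ∈ πℤ with h−5π < s₀ ≤ h−4π.

Let χ(s) equal 1 for s ≤ s₀, equal 0 for s ≥ s₀+2π, and be affine on S = [s₀,s₀+2π]. Put Γ(t,s) = ∫_{s₀}^s B on S, and Γ = 0 elsewhere. This is continuous, since B has mean zero. In this coordinate define

V = A₀ + χa + i(χB + Γ/2π).

Direct differentiation gives

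μ̃ = χμ + (1−χ)μ₀ + iE,  E = 1_S·(Γ_t−a)/4π.  (6)

The function E is real. It is bounded, because B_t = 2Im μ−A_s.

For s ≥ s₀+2π we have V = A₀. So V extends by reflection in both axes of the x-plane. By (2) it is an extension of v, and (a) and (b) hold.

**The weights.** The function |μ̃| is symmetric about the imaginary axis. Add to σ its mirror image and integrate only over π < s < h.

The hyperbolic density is 1/(r sin(s/r)). For s₀ ≤ s ≤ h we have s/r ≥ 2π/5, so

|∇log σ| ≤ (4+2cos(s/r))/(r sin(s/r)) ≤ 1/10.  (7)

Put

w(t) = π⁻¹∫_{s₀}^h (1−χ)σ ds.

Then |w′| ≤ w/10. The gradient of log σ is bounded in terms of r on all of π ≤ s ≤ h, so ∫w ≥ c_r∫_Wσ.

The measure (1−χ)ds on [s₀,s₀+4π] has mass 3π. Its mean distance from any point of S is at most 22π/9 < 8. By (7) and Jensen's inequality,

w(t) ≥ 3e^{−0.8}σ(t,s) ≥ (4/3)σ(t,s) for s ∈ S.  (8)

Identify each strip kπ < s < (k+1)π with 0 < s < π by the translation or reflection that preserves |μ|. Let σ₀ be the sum of the copies of σ from the strips between π and s₀. It is a weight by (W1) and (W2).

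Let σ₁ be w plus the two copies of χσ from S. By (7) and (8),

|∇σ₁| ≤ σ₁/10 + 3w/(4π) ≤ σ₁/2.

So σ₁ is a weight by (W3). By construction, ∫(σ₀+σ₁) = ∫_Wσ.

**The estimate.** Write ‖H‖_w² = ∫_ℝ∫₀^π |H|²w ds dt. By (6) and convexity,

|μ̃|² ≤ χ|μ|² + (1−χ)μ₀² + 2χ|ν||E| + E².

There is no cross term between μ₀ and iE, because μ₀ and E are real.

Reflection about the midpoint of S preserves |ν| and |E|, and exchanges χ with 1−χ. Integrating, and using (5) and (8), we get

∫_W|μ̃|²σ ≤ ∫|μ|²(σ₀+σ₁) − ‖ν‖_w² + (3/4)(2‖ν‖_w‖E‖_w+2‖E‖_w²).  (9)

It remains to bound E. On the cylinder, ∫|∇H|² = 4∫|∂̄H|² for H ∈ W^{1,2}. Apply this to H = √w·U₁, where U₁ = a+iB. Since |(√w)′| ≤ √w/20,

‖∇U₁‖_w ≤ 2‖ν‖_w + ‖U₁‖_w/10.

The function U₁ has mean zero in s, so Wirtinger's inequality gives ‖U₁‖_w ≤ ‖∇U₁‖_w. Thus ‖∇U₁‖_w ≤ (20/9)‖ν‖_w.

Similarly ‖a‖_w ≤ ‖a_s‖_w. Also ‖Γ_t‖_w ≤ 2‖B_t‖_w, because Γ_t vanishes at one end of an interval of length π. Therefore

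‖E‖_w ≤ (√5/4π)(20/9)‖ν‖_w ≤ 0.4‖ν‖_w.

The last term of (9) is at most 0.84‖ν‖_w². Since |ν| ≥ |Im μ|, inequality (4) follows. ∎

## 5. Packing

Let 𝒢_n be the set of maps Ψ_n∘G, where G is an n-word. The *length* of such a map is the length of the word. Since Ψ_{n+1} ∈ 𝒢_n, we have 𝒢_{n+1} ⊂ 𝒢_n. Put 𝒢 = ⋃𝒢_n.

The wedge W and the images of g₊ and g₋ are pairwise disjoint. Hence the *tiles* G(W), for G ∈ 𝒢, are pairwise disjoint.

For an integrable weight σ put σ^♯ = Σ_{G∈𝒢} G\*σ. The tiles must fit into the half-plane, so

∫_W σ^♯ = Σ_{G∈𝒢} ∫_{G(W)}σ ≤ ∫σ.  (P)

The partial sums are weights by (W2). By (P) they converge, so σ^♯ is a weight.

Given μ as in Lemma 4, define 𝒯μ to be G_\*μ̃ on each tile G(W), and zero elsewhere. This is a bounded Beltrami differential.

**Lemma 5.** *The difference 𝒯μ−μ is trivial. Thus 𝒯μ is again ∂̄ of an extension of u.*

*Proof.* Fix σ = |y−ω̄|⁻⁴ on ℍ. By (Z2), it suffices to approximate 𝒯μ−μ in L¹(σ) by trivial differentials. Constants may depend on μ and ω, but not on n or K.

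**Step 1: the approximations.** Fix n. Let O₁ be the neighbourhood of I_n with half the radius of O₂. Let O₀ be a smaller neighbourhood, of radius a fixed multiple of |ℓ_n|, such that

O₀ ⊂ W ∪ g₊(O₁) ∪ g₋(O₁) up to a null set.  (10)

This is possible because F_n(I_n) ⊂ I_n.

On O₂ consider the vector field

Z = V − Φ̇_n∘Ψ_n − Ψ_n\*U.

It vanishes on ℝ by (2). When it is written in normalized coordinates, the terms containing κ_n cancel. So Lemma 3 and (Z1) give |Z| ≤ C|ℓ_n|.

Take a cutoff ζ supported in O₂, equal to 1 on O₁, with |∇ζ| ≤ C/|ℓ_n|. Then τ = ∂̄(ζZ) is trivial and |τ| ≤ C. On O₁,

τ = μ̃ − Ψ_n\*μ = μ̃ − g_±\*μ̃.  (11)

Each G_\*τ, extended by zero, is trivial by (Z2), since G pulls back integrable holomorphic quadratic differentials to differentials of the same kind. Put

μ_{n,K} = μ + Σ G_\*τ,

where the sum is over the G ∈ 𝒢_n of length at most K. Then μ_{n,K}−μ is trivial.

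**Step 2: telescoping.** For a point y put z₀ = Ψ_n⁻¹(y) and z_{k+1} = g_±⁻¹(z_k), for as long as these are defined. Let Y be the closure of

(O₂ ∪ g₊(O₂∖ℝ) ∪ g₋(O₂∖ℝ)) ∖ O₀,

and let 𝒩(y) be the number of k with z_k ∈ Y.

Terms of the sum with z_k ∉ O₂ vanish. Those with z_k ∈ O₂∖O₀ are counted by 𝒩. By (11), the sum telescopes over each block of consecutive times spent in O₀. Every such block that does not start at time 0 is preceded by a visit to Y. Hence

|μ_{n,K}| ≤ C(1+𝒩).

Suppose z₀ ∈ O₀ and 𝒩(y) = 0. By (10), almost every such orbit stays in O₀, either forever or until it lands in W. If it lands by time K, telescoping gives μ_{n,K}(y) = 𝒯μ(y). Consequently

∫|μ_{n,K}−𝒯μ|σ ≤ Cσ{z₀,…,z_K ∈ O₀} + Cσ{y ∉ Ψ_n(O₀)} + C∫𝒩σ.  (12)

We let K → ∞ and then n → −∞.

**Step 3: the first two terms.** Let W_n be the union of the images of W under all n-words. By Lemma 2 and Koebe's theorem, each point of O₀∩ℍ is at bounded hyperbolic distance from a disc of definite hyperbolic radius inside W_n. So every weight σ′ satisfies ∫_{O₀}σ′ ≤ C∫_{W_n}σ′.

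Apply this to σ′ = ΣG\*σ, summed over the G ∈ 𝒢_n of length K. The first term of (12) is then at most a constant times the σ-mass of the tiles of 𝒢_n of length at least K. By (P), this tends to 0 as K → ∞.

The second term tends to 0 as n → −∞, because Ψ_n(O₀) contains a disc about 0 of radius c|ℓ_n|^r.

**Step 4: the last term.** Rescale the x-plane by ℓ_n. The components of int T_n∖I_n become

L₋ = (−β_n, f_n(1)) and L₊ = (1,β_n).

We claim that for each G ∈ 𝒢_n and each sign, G|ℍ extends univalently to (ℂ∖ℝ)∪L_±, and that the extension omits 0.

Indeed, Ψ_n maps (ℂ∖ℝ)∪L₊ into ℂ∖[0,∞). There each root continues univalently, with values in a single half-plane, on which all later branches are univalent. Also g₊(L₋) = L₊ and g₋(L₋) ⊂ L₋. The claim follows by induction on the length.

Each point of Y∩ℍ is at bounded hyperbolic distance from i in one of these two slit planes. By Koebe's theorem, |G′| at that point is comparable to its values on the disc |x−i| < ½. The same is true of |G|, since G omits 0. As σ ≍ (1+|y|)⁻⁴, it is also true of G\*σ.

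Undo the rescaling and sum over G. We obtain

∫𝒩σ = Σ_{G∈𝒢_n}∫_Y G\*σ ≤ C∫_{D_n}σ^♯,

where D_n is the disc with centre i|ℓ_n| and radius |ℓ_n|/2. These discs lie in W and escape to infinity as n → −∞. By (P), the right side tends to 0. ∎

## 6. Proof of Theorem B

For a bounded Beltrami differential define

‖μ‖² = sup (∫|μ|²σ)/(∫σ),

where the supremum is over integrable weights.

Inequalities (4) and (P) already give ‖𝒯μ‖ ≤ ‖μ‖. To get a strict contraction, we show that the negative term in (4) is effective once 𝒯 has been applied.

Let j ∈ ℤ. Apply Lemma 2 to Φ_n([e^j,e^{j+1}]) with n very negative, and compose with Ψ_n. This gives G ∈ 𝒢, univalent on |x| < d, with

G(0) ∈ [e^j,e^{j+1}] and d|G′(0)| ≍ e^j.

For a small fixed ε₁ > 0, consider the region

ε₁d < |x| < 2ε₁d,  π/r < arg x−π/2 < 2π/r.

By Lemma 4(b), on its image under G the differential 𝒯μ, written in the coordinate log y, is a real multiple of

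exp(2i arg(xG′(x)/G(x))).

By Koebe's theorem, arg(xG′(x)/G(x)) = arg x+O(ε₁) modulo π. So for ε₁ small,

|Im 𝒯μ| ≥ sin(π/r)|𝒯μ|  (13)

on this image. The image, or its conjugate, contains a disc of definite radius in the strip 0 < s < π, at bounded distance from t = j. These discs do not depend on μ.

Choose a function b with 0 ≤ b ≤ 1 and bounded gradient, supported in these discs and equal to 1 on their concentric halves. Then ∫wb ≥ c∫w whenever |w′| ≤ w/10.

Now let μ be a differential produced by 𝒯, so that it satisfies (13). Let σ be an integrable weight, and apply Lemma 4 to σ^♯. For a small fixed η ≤ sin²(π/r)/10, the density σ₁−ηwb is a weight by (W3). Hence

∫|𝒯μ|²σ = ∫_W|μ̃|²σ^♯

 ≤ ∫|μ|²(σ₀+σ₁−ηwb)

 ≤ (1−η′)‖μ‖² ∫_Wσ^♯

 ≤ (1−η′)‖μ‖² ∫σ.

Here η′ > 0 is independent of μ and σ, and the last step is (P).

Start with any extension U of u and put μ = ∂̄U. By Lemma 5 we may iterate 𝒯, and then ‖𝒯^kμ‖ → 0. For Q = (y−ω̄)⁻⁴, Lemma 5, (W1) and the Cauchy–Schwarz inequality give

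|∫μQ| = |∫(𝒯^kμ)Q| ≤ ‖𝒯^kμ‖∫|Q| → 0.

So u is affine by (Z2). As u(0) = 0, it is linear, and Lemma 3 gives ξ_n = 0 for all n. ∎

## 7. Proof of Theorem A

**Lemma 6.** *There are M, C and ε₀ > 0 with the following property. Suppose that, for |k| ≤ M, the point (r,φ_k) is within ε₀ of 𝒦, that ‖𝐑φ_k−φ_{k+1}‖ ≤ ε₀, and that A_k is an operator with ‖A_k−D𝐑(φ_k)‖ ≤ ε₀. Then any vectors ξ_k ∈ 𝔅 satisfy*

‖ξ₀‖ ≤ ½ max_{|k|≤M}‖ξ_k‖ + C max_{−M≤k<M}‖ξ_{k+1}−A_kξ_k‖.  (14)

*Proof.* Otherwise take counterexamples with M, C → ∞ and ε₀ → 0, normalized by ‖ξ₀‖ = 1. Then ‖ξ_k‖ ≤ 2, and the errors ξ_{k+1}−A_kξ_k tend to zero.

By compactness of 𝒦 and of the operators D𝐑, a subsequence converges in every coordinate. The limit is a tower with a bounded solution satisfying ‖ξ₀‖ = 1. This contradicts Theorem B. ∎

Along a two-sided sequence satisfying these hypotheses, define (𝔏ξ)_k = ξ_{k+1}−A_kξ_k. For bounded ξ, (14) gives

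‖ξ‖_∞ ≤ 2C‖𝔏ξ‖_∞.  (15)

This has two consequences.

**Local uniqueness.** Two towers with the same exponent that are uniformly close enough must coincide. Indeed, their difference solves 𝔏ξ = 0, where A_k is the average of D𝐑 on the segment joining them.

**Periodic shadowing.** On sequences of a fixed period, 𝔏 is an invertible shift plus a compact operator. By (15) and the Fredholm alternative it is invertible, with a bound independent of the period.

Suppose a periodic sequence is within e of 𝒦, has errors at most e for the exponent r, and |r′−r| ≤ e. If e is small, the quantitative inverse function theorem gives a periodic orbit for the exponent r′ within O(e) of the sequence.

Being renormalizable with a given permutation is an open condition at maps of 𝒦. So this orbit has the same combinatorics as the sequence. By (R1) it is a tower.

**Continuation in r.** Let Λ_r be the closure, in the product topology, of the periodic towers of exponent r. Shadowing and a passage to the limit give the following. For |r′−r| smaller than a fixed constant, each tower in Λ_r is uniformly O(|r′−r|)-close to a tower in Λ_{r′} with the same combinatorics.

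Suppose Λ_{r′} contains exactly one tower of each combinatorics, and r is close to r′. Then Λ_r contains at least one of each. Any two with the same combinatorics are close to the same tower of Λ_{r′}, so they coincide by local uniqueness.

The step size is uniform on [50,r₁]. Starting from (R4), finitely many steps give:

(∗) *For each r ∈ [50,r₁], the set Λ_r contains exactly one tower of each combinatorics of type ≤ p̄.*

The same steps produce a periodic tower for each periodic combinatorics. By (R1), every periodic point of R in 𝒰_r of type ≤ p̄ belongs to a periodic tower. This proves part 2.

**Convergence.** Let f have type ≤ p̄. By (R1), choose φ̂_k ∈ 𝓔 exponentially C¹-close to φ_{R^{kN}f}. By (R2), these points approach 𝒦.

The difference 𝐑φ̂_k−φ̂_{k+1} is exponentially small on [0,1] and bounded on Ω′. By the two-constants theorem it is O(θ₁^k) in 𝔅, with θ₁ < 1 independent of f.

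Suppose the shifts of (φ̂_k) along a sequence k_j converge to a tower. We may assume k_{j+1}−k_j → ∞. Repeating the segment from k_j to k_{j+1} gives periodic sequences whose errors tend to zero and which converge to that tower. By shadowing, the tower lies in Λ_r. Thus the closure of the periodic orbits attracts f.

Let g have the same combinatorics as f, and let ξ_k be the difference of their approximating sequences. By (∗), ξ_k → 0. With A_k the averaged derivative, we have ξ_{k+1}−A_kξ_k = O(θ₁^k).

Put m_k = sup_{j≥k}‖ξ_j‖. For large k, (14) gives

m_k ≤ ½ m_{k−M} + O(θ₁^k).

So m_k decays exponentially, at a rate independent of f and g. Cauchy's estimates convert this to the C¹ norm on [0,1]. Applying the result to R^if and R^ig for 0 ≤ i < N proves part 1.

**Hyperbolicity.** Along a tower in Λ_r, take A_k = D𝐑(φ_k). By (15), 𝔏 is injective on ℓ^∞(ℤ,𝔅).

It is also surjective. Approximate the tower and the right-hand side by periodic sequences, and solve the periodic problems. The solutions are uniformly bounded by (15). By compactness of D𝐑, a subsequence converges in every coordinate.

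Invertibility of 𝔏 on ℓ^∞ is equivalent to an exponential dichotomy, with constants controlled by ‖𝔏‖ and ‖𝔏⁻¹‖ [H, §7.6]. So Λ_r is uniformly hyperbolic.

The unstable dimension is finite by compactness. It is unchanged by uniformly small perturbations of the A_k [H, §7.6]. By continuation it equals its value at r = 50. There it is one by (R4); the choice of Ω is immaterial, because unstable vectors are images under arbitrarily high iterates of D𝐑 and so extend to the polynomial-like domains.

This proves part 3. Since r₁ and p̄ were arbitrary, Theorem A follows. ∎
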